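\documentclass[letterpaper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{dfn}[theorem]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Note on Rational Curves on Del Pezzo Surfaces\\ over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that every del Pezzo surface over a finite field contains infinitely many rational curves defined over that field. There is no restriction on the size or the characteristic of the field. As a consequence, such a surface has Zariski dense rational points over every infinite extension of its ground field. The new case is degree one. In that degree we also prove unirationality, over every finite field, for $103$ of the $112$ conjugacy classes to which Frobenius can belong.
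\end{abstract}

\section{Fiberwise Isogenies and Rational Multisections}
\label{secisog}
Let $Y$ be a smooth projective surface over a field $F$. By an {\it $F$-rational curve} on $Y$ we mean the image of a non-constant $F$-morphism $\PP^1_F\to Y$. Suppose that $h\colon Y\to\PP^1$ is a fibration whose generic fiber $C$ is a smooth curve of genus one over $K=F(\PP^1)$. Then $C$ is a torsor under its Jacobian $A$.

A divisor $D$ of degree $n>0$ on $C$ determines a finite morphism $C\to A$, $x\mapsto nx-D$. It also determines self-maps
\begin{equation}
\label{psi}
\psi_r\colon C\to C,\qquad \psi_r(x)=x+r(nx-D),\qquad r\geq 0,
\end{equation}
which satisfy $\psi_r(x)-\psi_r(x')=(1+rn)(x-x')$. We regard these as rational self-maps of $Y$ and call them {\it fiberwise isogenies}. A {\it multisection} is a geometrically integral curve on $Y$ that dominates $\PP^1$. Fiberwise isogenies take $F$-rational multisections to $F$-rational multisections. The following notion detects when they produce new ones.

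\begin{dfn}
Let $M$ be a multisection and let $x_1,\dots,x_d\in C(\overline K)$ be its points on the geometric generic fiber. We say that $M$ is {\em torsion} if all the differences $x_i-x_j$ have finite order in $A(\overline K)$.
\end{dfn}

\noindent This property is insensitive to extensions of $F$. Note that a multisection that is purely inseparable over the base is torsion.

\begin{prop}
\label{orbit}
If $M$ is an $F$-rational multisection that is not torsion, then there are infinitely many distinct curves among the $F$-rational curves $\psi_r(M)$.
\end{prop}
\begin{proof}
The points $nx_i-D$ are conjugate over $K$. If one had finite order, then all would, and so would their differences $n(x_i-x_j)$. Hence $nx_1-D$ has infinite order and the points $\psi_r(x_1)$ are pairwise distinct. A multisection contains only finitely many of them.
\end{proof}

\noindent We shall rule out torsion by means of the following necessary condition.

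\begin{prop}
\label{primary}
Assume that $C(K)=\varnothing$. Let $M$ be a torsion multisection that is separable of prime degree $\ell$ over the base. Then there are distinct points $z_1,\dots,z_\ell\in C(K^{\rm sep})$, permuted by the Galois group of $K$ in the same way as $x_1,\dots,x_\ell$, whose differences generate a non-trivial finite $\ell$-group $G\subset A(K^{\rm sep})$.
\end{prop}
\begin{proof}
Take $D=x_1+\dots+x_\ell$ in $(\ref{psi})$. Choose $r$ so that $1+r\ell$ is divisible by the prime-to-$\ell$ parts of the orders of all $x_i-x_j$, and put $z_i=\psi_r(x_i)$. The differences of the $z_i$ have $\ell$-power order. The Galois group is transitive on the $x_i$ and $\ell$ is prime, so the $z_i$ are either all distinct or all equal. In the second case $C$ would have a $K$-point.
\end{proof}

\section{Outline of the Paper}
A del Pezzo surface is a smooth projective geometrically integral surface $S$ with $-K_S$ ample. Its degree is $K_S^2$. Such a surface is rational over the algebraic closure, and one expects it to be unirational over the ground field as soon as it has a rational point. In degree one there is always a rational point, but unirationality is a long-standing problem. So are two of its consequences: the existence of rational curves over the ground field and, over infinite fields, the Zariski density of rational points. We settle these two questions for all surfaces defined over a finite field.

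\begin{theorem}
\label{mainA}
Let $S$ be a del Pezzo surface over a finite field $k$. Then $S$ contains infinitely many $k$-rational curves.
\end{theorem}

\noindent Each of these curves has infinitely many points over any infinite field containing $k$. This gives:

\begin{cor}
Let $S$ be a del Pezzo surface over a finite field $k$. Then $S(F)$ is Zariski dense for every infinite field $F\supset k$, and in particular for every global function field containing $k$.
\end{cor}

\noindent If $S$ has degree one, then Frobenius acts on the lattice $K_S^\perp\subset\Pic(S_{\overline k})$ through an element $w$ of the Weyl group $W({\rm E}_8)$. For most $w$ we obtain a stronger conclusion.

\begin{theorem}
\label{mainB}
Let $S$ be a del Pezzo surface of degree one over a finite field $k$. If $\det(1-w)\neq 1$, then $S$ is unirational over $k$.
\end{theorem}

\noindent By Carter's tables \cite{carter}, the equality $\det(1-w)=1$ holds for exactly nine of the $112$ conjugacy classes of $W({\rm E}_8)$. For those nine classes we prove Theorem \ref{mainA}, but we do not prove unirationality in general.

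The surfaces of higher degree are well understood. We use the following result, due to Manin \cite{manin} and Koll\'ar \cite{kollarcubic} in degree at least three, and to Salgado, Testa and V\'arilly-Alvarado \cite{stva} and Festi and van Luijk \cite{fvl} in degree two.

\begin{theorem}
\label{known}
Every del Pezzo surface of degree at least two over a finite field is unirational over that field.
\end{theorem}

\noindent In degree one, Koll\'ar and Mella \cite{km} proved unirationality in the presence of a conic bundle, in characteristic different from two. Their work covers the case $\det(1-w)=0$ of Theorem \ref{mainB} in odd characteristic. Further unirational surfaces of degree one were recently constructed by Cheltsov, Loginov, Orlov and Prokhorov \cite{clop}. Salgado and van Luijk \cite{svl} gave sufficient conditions for the density of rational points. For arbitrary separably rationally connected varieties, Koll\'ar and Szab\'o \cite{ks} found rational curves through prescribed points, provided the finite field is large in terms of the number of points. Over a fixed field their theorem does not yield infinitely many curves, and over small fields it yields none.

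Several of our tools come from earlier work. Moving a non-torsion multisection by the group law, as in Proposition \ref{orbit}, is the method of Bogomolov, Harris and Tschinkel \cite{bt,ht}. The pencils in Section \ref{sechalphen} are the classical pencils of Halphen; see Dolgachev \cite{dolgachev}. Passing from a unirational genus-one fibration to its Jacobian is a known source of unirational varieties; see Massarenti \cite{massarenti} and \cite{clop}. In Section \ref{sectwist} we start instead from the Jacobian and look for a suitable torsor. The idea of sweeping out a surface in characteristic $p$ by isogenous images of a moving multisection of degree $p$, which we use in Section \ref{secmoving}, appears in Zou's work on supersingular K3 surfaces \cite{zou}.

The main difficulty over a small field is that nothing can be chosen in general position. Two facts replace such a choice. When $\det(1-w)=1$, the Halphen pencil attached to a rational point never has a reducible fiber (Lemma \ref{automatic}). On a pencil of prime index $\ell\neq p$ without reducible fibers, the exceptional curve is never torsion (Theorem \ref{nontorsion}). The surfaces with no suitable point of order prime to $p$ are then isolated by point counts and treated with pencils of index $p$.

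\section{Halphen Pencils in Degree One}
\label{sechalphen}
In this section $S$ is a del Pezzo surface of degree one over a field $F$ of characteristic $p>0$. We recall some standard facts \cite[III.3]{kollarbook}, \cite{manin}. The surface is a sextic
\begin{equation}
\label{weier}
y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6
\end{equation}
in $\PP(1,1,2,3)$. Here $a_i$ is a binary form of degree $i$, which we often write as a polynomial in an affine coordinate $t$. The pencil $|-K_S|$ has a single base point $O$. Each member $E$ is a geometrically integral curve of arithmetic genus one, smooth at $O$. We identify its smooth locus $E^{\rm sm}$ with $\Pic^0(E)$, taking $O$ as origin.

The lattice $\Lambda=K_S^\perp\subset\Pic(S_{\overline F})$ is negative definite of type ${\rm E}_8$, and $\Pic(S_{\overline F})=\Lambda\oplus\ZZ K_S$. Restriction to $E$ gives a Galois-equivariant homomorphism
$$\varphi_E\colon\Lambda\to E^{\rm sm}(\overline F).$$
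If $\delta\in\Lambda$ is a root, then $\delta-K_S$ is the class of a $(-1)$-curve. This curve avoids $O$, for otherwise it would be a component of the anticanonical curve through any of its other points. It meets $E$ at the point $\varphi_E(\delta)$. Therefore
\begin{equation}
\label{roots}
\varphi_E(\delta)\neq O\quad\text{for every root }\delta\in\Lambda .
\end{equation}

\subsection{The Fibration Attached to a Torsion Point}
Fix a member $E\in|-K_S|$ defined over $F$ and a point $P\in E^{\rm sm}(F)$ of finite order $n\geq1$. Let $Y_P$ be the blow-up of $S$ at $P$, with exceptional curve $e_P$. The strict transform $\widetilde E\cong E$ is anticanonical on $Y_P$, and its normal bundle $N=\OO_E(O-P)$ has order $n$.

For $0<i<n$ the line bundle $N^i$ has no cohomology. The sequences
$$0\to\OO((i-1)\widetilde E)\to\OO(i\widetilde E)\to N^i\to0$$
then show that $h^0(i\widetilde E)=1$ for $0\leq i<n$ and that $|n\widetilde E|$ is a pencil without base points. We obtain a fibration
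$$h_P\colon Y_P\to\PP^1$$
with connected fibers of arithmetic genus one and with $h_P^*(\infty)=n\widetilde E$. The curve $e_P$ is an $F$-rational multisection of degree $n$, totally ramified over $\infty$. For $n>1$ there is no section, even over $\overline F$. For $P=O$ we get the elliptic surface defined by $(\ref{weier})$, which we denote by $\EE\to\PP^1$.

\begin{dfn}
The point $P$ is {\bf admissible} if there is no root $\delta\in\Lambda$ for which $\varphi_E(\delta)$ is a multiple of $P$.
\end{dfn}

\noindent By $(\ref{roots})$, the point $O$ is admissible.

\begin{lem}
\label{jacobian}
If $P$ is admissible, then the generic fiber of $h_P$ is smooth. Its Jacobian $A$, regarded over $K=\overline F(\PP^1)$, has the following properties.
\begin{itemize}
\item[(a)] $A(K)\cong K_{Y_P}^\perp/\ZZ K_{Y_P}\cong\Lambda$.
\item[(b)] Every bad reduction of $A$ is of type ${\rm I}_1$ or ${\rm II}$. In particular, all poles of $j(A)$ are simple. The reduction at $\infty$ has the same type as the curve $E$.
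\item[(c)] If $p\leq5$ and $A$ is ordinary, then $j(A)\notin K^p$.
\end{itemize}
\end{lem}
\begin{proof}
We may assume that $F=\overline F$. One has $K_{Y_P}^\perp=\Lambda\oplus\ZZ K_{Y_P}$. A component of a reducible fiber would be a $(-2)$-curve disjoint from $\widetilde E$. Its class would be $\delta+mK_{Y_P}$ with $\delta$ a root, and restriction to $\widetilde E$ would show that $\varphi_E(\delta)$ is a multiple of $P$. Hence all fibers are irreducible, and the vertical divisor classes form the group $\ZZ K_{Y_P}$.

The group of divisor classes of degree zero on the generic fiber $C$ is therefore $K_{Y_P}^\perp/\ZZ K_{Y_P}\cong\Lambda$. If $C$ were not smooth, the fibration would be quasi-elliptic and this group would be killed by $p$. So $C$ is smooth. Since ${\rm Br}(K)=0$, we obtain (a).

If a relatively minimal elliptic fibration over an algebraically closed field has a fiber of type $mT$, then its Jacobian has reduction of type $T$ at that place \cite[Theorem 6.6]{llr}. This gives (b).

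For (c), suppose that $j(A)\in K^p$. By (b), $j(A)$ is constant. It is non-zero, because $j=0$ is supersingular for $p\leq5$. Thus $A$ is a twist of a constant ordinary curve whose automorphism group has order two or four. That group fixes a point of order two. Hence $A(K)$ has torsion, which contradicts (a).
\end{proof}

\subsection{Properties of the Exceptional Curve}

\begin{theorem}
\label{nontorsion}
Let $P$ be an admissible point of prime order $\ell$. Assume one of the following:
\begin{itemize}
\item[(a)] $\ell\neq p$;
\item[(b)] $\ell=p\leq5$ and $e_P$ is separable over the base of $h_P$.
\end{itemize}
Then $e_P$ is not torsion. Consequently, $S$ contains infinitely many $F$-rational curves.
\end{theorem}
\begin{proof}
The last assertion follows from the first by Proposition \ref{orbit}. To prove the first, we may assume that $F=\overline F$. In both cases the function field $L$ of $e_P$ is separable of degree $\ell$ over $K=F(\PP^1)$. Let $\Gamma\subset\mathfrak S_\ell$ be the Galois group of its normal closure. Suppose that $e_P$ is torsion, and take $z_1,\dots,z_\ell$ and $G$ as in Proposition \ref{primary}. The Galois action on $G$ factors through $\Gamma$.

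In case (b), there is a point $T\in A(K^{\rm sep})$ of order $p$, so $A$ is ordinary. The dual of $A\to A/\langle T\rangle$ is purely inseparable of degree $p$. It follows that $j(A)\in(K^{\rm sep})^p\cap K=K^p$, contrary to Lemma \ref{jacobian}(c). From now on $\ell\neq p$.

\smallskip
{\it Suppose that $j(A)$ is not constant.} A Galois-stable line in $A[\ell]$ would give a non-constant, hence surjective, morphism $\PP^1\to X_0(\ell)$. Over the cusp of width $\ell$, the function $j(A)$ would have a multiple pole. So $A[\ell]$ is irreducible, and therefore $A[\ell]\subset G$. At a pole of $j(A)$, inertia acts on $A[\ell]$ by a non-trivial transvection. The determinant of $A[\ell]$ is trivial by the Weil pairing. The Galois image on $A[\ell]$ is thus ${\rm SL}_2(\FF_\ell)$, and this group is a quotient of $\Gamma$.

A non-trivial normal subgroup of a transitive group of prime degree $\ell$ is transitive, so its order is divisible by $\ell$. Since $\ell^2\nmid|\Gamma|$, we conclude that $\Gamma\cong{\rm SL}_2(\FF_\ell)$. For $\ell=2$ this group does not embed in $\mathfrak S_2$. For odd $\ell$ its center is a normal subgroup of order two. Both are contradictions.

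\smallskip
{\it Suppose that $j(A)$ is constant.} Then $E$ is not nodal, by Lemma \ref{jacobian}(b). It is not cuspidal, since it has a point of order $\ell\neq p$. So $A$ has good reduction at $\infty$, and the inertia group there acts trivially on $G$. As $L$ is totally ramified at $\infty$, this inertia group contains an element $\tau$ that permutes the $z_i$ cyclically. Put $T=\tau z_1-z_1$. Then $\tau^iz_1=z_1+iT$ for all $i$. Hence $G=\langle T\rangle$ has order $\ell$, and $\{z_1,\dots,z_\ell\}$ is an affine line over $\FF_\ell$. The Galois group acts on this line by affine maps, with linear part the character $\chi$ by which it acts on $G$.

The composition factors of $A[\ell]$ are $\chi$ and $\chi^{-1}$. Let $v$ be a place of bad reduction. It is of type ${\rm II}$, so $A(K_v)$ has no $\ell$-torsion. Thus $\chi$ is ramified at $v$, and the conductor exponents satisfy
$$f_v(A)=2+2\,{\rm Sw}_v(\chi)=2f_v(\chi).$$
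A non-constant elliptic curve over $F(\PP^1)$ has rank at most $\sum_vf_v(A)-4$; see \cite{ulmer}. Our curve has $A(K)\cong\ZZ^8$. It follows that
\begin{equation}
\label{cond}
\sum_vf_v(\chi)\geq6 .
\end{equation}

Let $V$ be the permutation representation on the $z_i$. The exponent $d_v$ of the discriminant of $L/K$ is the Artin conductor of $V$ \cite[Chapter VI]{serre}:
$$d_v=\int_{-1}^\infty{\rm codim}\,V^{I_v^u}\,du ,$$
where the $I_v^u$ are the ramification groups in the upper numbering. An affine map of $\FF_\ell$ with non-trivial linear part has exactly one fixed point, and hence at most $(\ell+1)/2$ orbits. The integrand is therefore at least $(\ell-1)/2$ whenever $\chi(I_v^u)\neq1$. This gives $d_v\geq\frac{\ell-1}{2}f_v(\chi)$, and $(\ref{cond})$ yields $\sum_vd_v\geq3(\ell-1)$. But $L$ has genus zero, so $\sum_vd_v=2(\ell-1)$ by the Riemann--Hurwitz formula. This contradiction completes the proof.
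\end{proof}

\noindent The next lemma is a sufficient condition for the separability required in case (b). We write $j(t)$ for the $j$-invariant of $(\ref{weier})$.

\begin{lem}
\label{separable}
Let $E$ be the anticanonical curve $t=t_0$. Assume that $E$ is smooth, that $j'(t_0)\neq0$, and that $P\in E(F)$ has order $p$. Then $e_P$ is separable over the base of $h_P$.
\end{lem}
\begin{proof}
We may assume that $F=\overline F$ and $t_0=0$. View $h=h_P$ as a rational function on $S$. Near a point of $E\setminus\{P\}$, it is a unit divided by the $p$-th power of a local equation of $E$. So $dh/h$ restricts to a rational section $\theta$ of $\Omega^1_S|_E$ that is regular away from $P$. The image of $\theta$ in $\Omega_E^1$ is the logarithmic differential of a function with divisor $pP-pO$. This differential is regular. It is non-zero because $P-O$ is not principal. Hence it generates $\Omega^1_E$.

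Choose local coordinates $(\xi,t)$ at $P$ and write $h=g/t^p$. The function $g$ has multiplicity $p$ at $P$, and $g(\xi,0)$ has order exactly $p$. If $g_p$ is the leading form of $g$, then $h|_{e_P}=g_p(\xi,t)/t^p$. Suppose that this map is inseparable. Then $g_p$ has no term $\xi^{p-1}t$, so $(\partial g/\partial t)(\xi,0)$ has order at least $p$. Thus the coefficient of $dt$ in $\theta$ is regular at $P$. The coefficient of $d\xi$ is regular by the first paragraph.

Pulling $\theta$ back to $\EE$, we obtain a splitting of $\Omega^1_{\EE}|_E\to\Omega^1_E$. The Kodaira--Spencer class of $\EE\to\PP^1$ therefore vanishes at $t_0$. This forces $j'(t_0)=0$, a contradiction.
\end{proof}

\subsection{Moving the Torsion Point}
\label{secmoving}

\begin{prop}
\label{moving}
Let $S$ be defined over a field $k$ and put $F=k(s)$. Let $P\in S(F)\setminus S(k)$ be a point that satisfies the hypotheses of Theorem \ref{nontorsion} on $S_F$. Then $S$ is unirational over $k$.
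\end{prop}
\begin{proof}
The curves $\psi_r(e_P)$ are infinitely many, and each has degree at most $\ell$ over the base. Since $\ell\widetilde E$ is a fiber, $\psi_r(e_P)\cdot\widetilde E=1$. If $\psi_r(e_P)\neq e_P$, its image $R_r\subset S_F$ therefore satisfies
$$-K_S\cdot R_r=1+{\rm mult}_PR_r .$$
By the Hodge index theorem, a curve of anticanonical degree one is a $(-1)$-curve or a member of $|-K_S|$. Only finitely many of these are rational, since the generic member of $|-K_S|$ is smooth. So infinitely many of the $R_r$ contain $P$.

A parametrization $\PP^1_F\to R_r$ defines a rational map $\PP^1\times\PP^1\dashrightarrow S$ over $k$. If this map is not dominant, then $R_r$ is the base change of a curve on $S$. Since $P$ is non-constant, at most one such curve contains $P$. Hence one of these maps is dominant.
\end{proof}

\begin{lem}
\label{chartwo}
Let $S$ be defined over a finite field $k$ of characteristic two. If the generic fiber of $\EE$ is ordinary, then $S$ is unirational over $k$.
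\end{lem}
\begin{proof}
The generic fiber has a unique point $P$ of order two. It is defined over a finite purely inseparable extension of $k(t)$, which has the form $F=k(s)$. Regard $P$ as a point of $S(F)$ lying on the smooth anticanonical curve $E$ with transcendental parameter $t\in F$. By Lemma \ref{jacobian}(a), applied to $\EE$, the map $\varphi_E$ is injective. Its image has no torsion, so $P$ is admissible. By Lemma \ref{jacobian}(c) we have $j'(t)\neq0$. Now apply Lemma \ref{separable} and Proposition \ref{moving}.
\end{proof}

\section{Del Pezzo Surfaces over a Finite Field}
Let $k$ be a field with $q$ elements and characteristic $p$. A unirational surface over $k$ contains infinitely many $k$-rational curves, because the plane does. In view of Theorem \ref{known}, it remains to consider a del Pezzo surface $S$ of degree one over $k$. Let $w$ be the isometry of $\Lambda$ induced by Frobenius. It has finite order, so $\det(1-w)$ is a non-negative integer. There are two possibilities:
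\begin{itemize}
\item[(a)] $\det(1-w)\neq1$;
\item[(b)] $\det(1-w)=1$.
\end{itemize}
We call $S$ {\bf non-unimodular} in case (a) and {\bf unimodular} in case (b).

\subsection{Twisted Fibrations in the Non-Unimodular Case}
\label{sectwist}
By Lemma \ref{jacobian}(a), the sections of $\EE_{\overline k}\to\PP^1$ form the group $\Lambda$, which acts on $\EE_{\overline k}$ by translations. Let $m$ be the order of $w$, and let $\lambda\in\Lambda$ satisfy
\begin{equation}
\label{norm}
\lambda+w\lambda+\dots+w^{m-1}\lambda=0 .
\end{equation}
Composing Frobenius with translation by $\lambda$ gives a descent datum, and hence a $k$-form $\EE_\lambda\to\PP^1$ of $\EE\to\PP^1$. Frobenius acts on the geometric sections of $\EE_\lambda$ by $\mu\mapsto w\mu+\lambda$. Translations act trivially on divisor classes of degree zero on the generic fiber, so Frobenius acts on $K_{\EE_\lambda}^\perp/\ZZ K_{\EE_\lambda}\cong\Lambda$ by $w$.

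The generic fiber of $\EE_\lambda$ is a torsor under that of $\EE$. As in Section \ref{secisog}, there is a dominant rational map $\EE_\lambda\dashrightarrow\EE$. To prove that $S$ is unirational, it is thus enough to find one unirational surface $\EE_\lambda$.

\begin{lem}
\label{contract}
The surface $S$ is unirational over $k$ in each of the following cases:
\begin{itemize}
\item[(a)] some $\EE_\lambda$ has a Galois-stable set of $d\geq2$ disjoint $(-1)$-curves;
\item[(b)] there is a root $\delta\in\Lambda$ with $w\delta=-\delta$;
\item[(c)] either $S$ or some $\EE_\lambda$ is a relatively minimal conic bundle with singular fibers over two distinct $k$-points of the base.
\end{itemize}
\end{lem}
\begin{proof}
(a) The fibers of $\EE_\lambda$ are anticanonical and irreducible, and its $(-1)$-curves are sections. Contract the $d$ curves. The resulting smooth surface has canonical self-intersection $d$, and its anticanonical class is positive on every curve. It is therefore a del Pezzo surface of degree $d$, and Theorem \ref{known} applies.

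(b) The element $\lambda=\delta$ satisfies $(\ref{norm})$. The sections $0$ and $\delta$ are disjoint by $(\ref{roots})$, and on $\EE_\delta$ they are exchanged by Frobenius. Apply (a).

(c) Choose one geometric component from each of the two fibers, say $e_1$ and $e_2$. By relative minimality, Frobenius sends $e_i$ to the other component of its fiber. It therefore negates the class $e_1-e_2$. This class has square $-2$ and is orthogonal to the canonical class, so it defines a root of $\Lambda$. Apply (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
We use two standard facts. First, a minimal geometrically rational surface over $k$ is either a del Pezzo surface of Picard rank one or a relatively minimal conic bundle \cite{iskovskikh}. Over a finite field, the base of the bundle and its smooth fibers over $k$-points are isomorphic to $\PP^1_k$. Second, a conic bundle is unirational if it contains a $k$-rational curve that dominates the base. Indeed, after base change to the normalization of that curve it has a section. By Lemma \ref{contract}(c), we may assume that each minimal conic bundle met below has at least $q\geq2$ smooth fibers over $k$-points.

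Suppose first that $\det(1-w)=0$, so that $S$ has Picard rank at least two. If $S$ is not minimal, it is birational to a del Pezzo surface of higher degree, and Theorem \ref{known} applies. Otherwise $S$ is a minimal conic bundle. Let $B$ be a smooth fiber over a $k$-point. Its class is $-2K_S+\mu$, with $\mu\in\Lambda$ and $\mu^2=-4$. The Bertini involution takes $B$ to a $k$-rational curve of class $-2K_S-\mu$. This curve has intersection number $8$ with $B$, so it dominates the base.

Suppose next that $\det(1-w)>1$. Every element of $\Lambda$ then satisfies $(\ref{norm})$. Choose $\lambda\notin(1-w)\Lambda$. The elliptic fibration on $\EE_\lambda$ has no section over $k$, so no $(-1)$-curve is defined over $k$. If $\EE_\lambda$ is not minimal, Lemma \ref{contract}(a) applies. Otherwise, since $K_{\EE_\lambda}^2=0$, it is a minimal conic bundle. Let $B_1$ and $B_2$ be distinct smooth conic fibers over $k$-points. They are $k$-rational multisections of degree two of the elliptic fibration.

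If both are inseparable over the base of that fibration, then $p=2$ and they cut out linearly equivalent divisors $2x_1$ and $2x_2$ on the geometric generic fiber. Thus $x_1-x_2$ has order two. The generic fiber of $\EE$ is then ordinary, and Lemma \ref{chartwo} applies.

Finally, assume that $B_1$ is separable. If it were torsion, Proposition \ref{primary} would give a non-trivial Galois-stable cyclic $2$-group in the generic fiber of $\EE$. Its element of order two would be a torsion section of $\EE$, contrary to Lemma \ref{jacobian}(a). By Proposition \ref{orbit}, the surface $\EE_\lambda$ therefore contains infinitely many $k$-rational curves. Only finitely many of them lie in conic fibers, since the base has finitely many $k$-points. Any of the others dominates the base of the conic bundle, and so $\EE_\lambda$ is unirational.
\end{proof}

\subsection{Rational Curves in the Unimodular Case}
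From now on $S$ is unimodular. For $t\in\PP^1(k)$, write $E_t$ for the corresponding anticanonical curve. Every point of $E_t^{\rm sm}(k)$ has finite order.

\begin{lem}
\label{automatic}
For every $t\in\PP^1(k)$, every point $P\in E_t^{\rm sm}(k)$ is admissible.
\end{lem}
\begin{proof}
Write $\varphi=\varphi_{E_t}$, and suppose that $\varphi(\delta)$ is a multiple of $P$ for some root $\delta$. This point is fixed by Frobenius, so $(1-w)\delta\in\ker\varphi$. The subgroup $\ker\varphi$ is stable under $w$. Since $\det(1-w)=1$, the Cayley--Hamilton theorem shows that $(1-w)^{-1}\in\ZZ[w]$. Hence $\delta\in\ker\varphi$, which contradicts $(\ref{roots})$.
\end{proof}

\begin{lem}
\label{count}
One has $\sum_{t\in\PP^1(k)}\left(\#E_t(k)-1\right)=q^2+q(1+\tr w)\geq q^2$.
\end{lem}
\begin{proof}
The sum equals $\#S(k)-1$, so the equality is Weil's formula \cite{manin}. The characteristic polynomial of $w$ is a product of cyclotomic polynomials $\Phi_m$ with $\Phi_m(1)=1$. No such $m$ is prime. The factor $\Phi_m$ contributes the M\"obius value $\mu(m)$ to the trace. This value is negative only if $m$ has at least three prime factors, and then $\deg\Phi_m\geq8$, so $\Phi_m$ is the only factor. Thus $\tr w\geq-1$.
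\end{proof}

\noindent If some group $E_t^{\rm sm}(k)$ has an element of prime order $\ell\neq p$, then Lemma \ref{automatic} and Theorem \ref{nontorsion}(a) prove Theorem \ref{mainA} for $S$. The following proposition covers the remaining surfaces, and so completes the proof of Theorem \ref{mainA}.

\begin{prop}
Let $S$ be unimodular, and assume that $E_t^{\rm sm}(k)$ is a $p$-group for every $t\in\PP^1(k)$. Then $S$ contains infinitely many $k$-rational curves.
\end{prop}
\begin{proof}
A cuspidal curve $E_t$ contributes $q$ to the sum in Lemma \ref{count}. A smooth supersingular curve $E_t$ has no point of order $p$, so under our assumption it contributes zero. If $p$ is odd, then no $E_t$ is nodal, since its smooth locus would have $q\pm1$ rational points. We treat three cases according to the characteristic.

\medskip
\noindent{\bf Characteristic two.} By Lemma \ref{chartwo} we may assume that $a_1=0$ in $(\ref{weier})$. The curves $E_t$ over the zeros of $a_3$ are then cuspidal, and the others are smooth and supersingular. By Lemma \ref{count}, the non-zero cubic form $a_3$ has at least $q\geq2$ distinct rational zeros. One of them is simple. We place it at $t=0$, so that $a_3=bt+\cdots$ with $b\neq0$.

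Choose a point $P=(x_0,y_0)\in E_0^{\rm sm}(k)$ other than $O$. It has order two and is admissible by Lemma \ref{automatic}. Since $E_0$ is smooth at $P$, the $x$-derivative of the right side of $(\ref{weier})$ does not vanish there. So $\eta=y-y_0$ and $t$ are local coordinates on $S$. Solving $(\ref{weier})$ for $x$, we find $c\in k$ such that $x-x_0-ct$ has multiplicity two at $P$, with leading form proportional to $\eta^2+b\eta t+c't^2$ for some $c'\in k$. We may therefore take $h_P=(x-x_0-ct)/t^2$. Its restriction to $e_P$ is separable because $b\neq0$. Theorem \ref{nontorsion}(b) now applies.

\medskip
\noindent{\bf Characteristic three.} Since $(\sqrt q+1)^2<3q$, each smooth $E_t$ has at most $q$ rational points. As $(q+1)(q-1)<q^2$, Lemma \ref{count} shows that some $E_t$ is cuspidal. Choose coordinates in which $a_1=a_3=0$ and $E_0$ is the curve $y^2=x^3$. The equation of $S$ becomes
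$$y^2=x^3+u_1(x)t+u_2(x)t^2+\cdots,\qquad u_i(x)=\alpha_ix^2+\beta_ix+\gamma_i .$$
Let $F=k(s)$ and $P=(x_0,y_0)=(s^2,s^3)\in E_0^{\rm sm}(F)$. This point has order three. It is admissible by $(\ref{roots})$, because $\varphi_{E_0}$ takes values in $E_0(\overline k)$ while $\pm P$ are non-constant.

Put $\xi=x-x_0$. Then $(\xi,t)$ are local coordinates at $P$. Define $c_1,c_2,c_3\in F$ by
$$2y_0c_1=u_1(x_0),\qquad c_1^2+2y_0c_2=u_2(x_0),\qquad 2y_0c_3=u_1'(x_0),$$
and set $g=y_0+c_1t+c_2t^2+c_3\xi t$. The function $y^2-g^2$ has multiplicity three at $P$, with leading form
\begin{equation}
\label{cubic}
\xi^3+\alpha_1\xi^2t+\left(u_2'(x_0)-\frac{u_1(x_0)u_1'(x_0)}{2x_0^3}\right)\xi t^2+c_4t^3
\end{equation}
for some $c_4\in F$. The function $y+g$ is a unit at $P$, and $y=g$ is a member of $|-3K_S|$. We may therefore take $h_P=(y-g)/t^3$. Its restriction to $e_P$ is a constant multiple of $(\ref{cubic})$ divided by $t^3$.

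If this restriction is separable, then $S$ is unirational by Proposition \ref{moving}. Otherwise the two middle coefficients of $(\ref{cubic})$ vanish:
$$\alpha_1=0,\qquad 2x_0^3(2\alpha_2x_0+\beta_2)=\beta_1(\beta_1x_0+\gamma_1).$$
Since $x_0$ is transcendental over $k$, this gives $\alpha_1=\alpha_2=\beta_1=\beta_2=0$. Thus $a_2=0$ and $t^3$ divides $a_4$. All smooth curves $E_t$ are then supersingular. The singular ones lie over the zeros of the quartic form $a_4$, so there are at most two of them. The sum in Lemma \ref{count} is at most $2q<q^2$, a contradiction.

\medskip
\noindent{\bf Characteristic at least five.} Write $S$ as $y^2=x^3+a_4x+a_6$. The only power of $p$ between $(\sqrt q-1)^2$ and $(\sqrt q+1)^2$ is $q$, so every smooth $E_t$ has exactly $q$ rational points. Let $\nu$ be the number of $t\in\PP^1(k)$ with $E_t$ cuspidal. The sum in Lemma \ref{count} equals $q^2-1+\nu$ and is divisible by $q$. Hence $\nu=1$ or $\nu=q+1$. At each of these $\nu$ points both $a_4$ and $a_6$ vanish, and the zero of $a_6$ is simple because $S$ is smooth.

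Suppose that $\nu=q+1$. Then $q=5$, $a_4=0$ and $a_6=\gamma(t^5-t)$ with $\gamma\in\FF_5^\times$. For $t\in\FF_{25}\setminus\FF_5$ we have $a_6(t)^4=-1$, so $a_6(t)$ is a cube and a non-square in $\FF_{25}$. The corresponding anticanonical curve is the quadratic twist of $y^2=x^3+1$. The latter has $36$ points over $\FF_{25}$, so the twist has $16$. It follows that
$$\#S(\FF_{25})=1+6\cdot25+20\cdot15=451 .$$
Weil's formula gives $\tr w^2=-8$. Thus $w^2=-1$ and $\det(1-w)=16$, contrary to unimodularity.

So $\nu=1$. Place the cuspidal curve at $t=\infty$, so that $\deg a_4\leq3$ and $\deg a_6=5$. The Hasse invariant $H(t)$ is the coefficient of $x^{p-1}$ in $(x^3+a_4x+a_6)^{(p-1)/2}$. Explicitly,
\begin{equation}
\label{hasse}
H=\sum_{4i+6m=p-1}\frac{\left(\frac{p-1}{2}\right)!}{(i+2m)!\;i!\;m!}\;a_4^i\,a_6^m .
\end{equation}
All the coefficients here are non-zero modulo $p$, and $\deg H<p-1$. For $t\in k$ one has
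$$\#E_t(k)\equiv1-H(t)^{(q-1)/(p-1)}\pmod p ;$$
see \cite[proof of Theorem V.4.1]{silverman}. The polynomial $H^{(q-1)/(p-1)}-1$ therefore has $q$ roots and degree less than $q-1$. Hence $H$ is a non-zero constant.

This is impossible for $p\geq7$. If $a_4=0$, then $H$ is zero or a multiple of a positive power of $a_6$. If $a_4\neq0$, the degrees of the terms of $(\ref{hasse})$ increase strictly with $m$, because $2\deg a_6>3\deg a_4$. For $p\geq7$ there is a term with $m\geq1$, so $\deg H>0$.

It remains to consider $p=5$. Here $H=2a_4$, so $a_4$ is a non-zero constant and
$$j(t)=1728\,\frac{4a_4^3}{4a_4^3+27a_6(t)^2}.$$
The generic fiber of $\EE$ is ordinary, so $a_6'\neq0$ by Lemma \ref{jacobian}(c). Since $\deg a_6'\leq3<q$, there is $t_0\in k$ with $a_6'(t_0)\neq0$. Also $a_6(t_0)\neq0$, for otherwise $(0,0)$ would be a rational point of order two on $E_{t_0}$. Hence $j'(t_0)\neq0$.

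The smooth curve $E_{t_0}$ has $q$ rational points, so it has a rational point $P$ of order five. This point is admissible by Lemma \ref{automatic}, and $e_P$ is separable over the base by Lemma \ref{separable}. Theorem \ref{nontorsion}(b) gives infinitely many $k$-rational curves on $S$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bt} F. Bogomolov and Yu. Tschinkel, {\it Density of rational points on elliptic K3 surfaces}, Asian J. Math. {\bf 4} (2000), 351--368.

\bibitem{carter} R. W. Carter, {\it Conjugacy classes in the Weyl group}, Compositio Math. {\bf 25} (1972), 1--59.

\bibitem{clop} I. Cheltsov, K. Loginov, D. Orlov and Yu. Prokhorov, {\it Unirational del Pezzo surfaces of degree one}, arXiv:2608.15435.

\bibitem{dolgachev} I. Dolgachev, {\it On rational surfaces with a pencil of elliptic curves}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 30} (1966), 1073--1100.

\bibitem{fvl} D. Festi and R. van Luijk, {\it Unirationality of del Pezzo surfaces of degree 2 over finite fields}, Bull. London Math. Soc. {\bf 48} (2016), 135--140.

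\bibitem{ht} J. Harris and Yu. Tschinkel, {\it Rational points on quartics}, Duke Math. J. {\bf 104} (2000), 477--500.

\bibitem{iskovskikh} V. A. Iskovskikh, {\it Minimal models of rational surfaces over arbitrary fields}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 43} (1979), 19--43.

\bibitem{kollarbook} J. Koll\'ar, {\it Rational Curves on Algebraic Varieties}, Springer, 1996.

\bibitem{kollarcubic} J. Koll\'ar, {\it Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu {\bf 1} (2002), 467--476.

\bibitem{km} J. Koll\'ar and M. Mella, {\it Quadratic families of elliptic curves and unirationality of degree 1 conic bundles}, Amer. J. Math. {\bf 139} (2017), 915--936.

\bibitem{ks} J. Koll\'ar and E. Szab\'o, {\it Rationally connected varieties over finite fields}, Duke Math. J. {\bf 120} (2003), 251--267.

\bibitem{llr} Q. Liu, D. Lorenzini and M. Raynaud, {\it N\'eron models, Lie algebras, and reduction of curves of genus one}, Invent. Math. {\bf 157} (2004), 455--518.

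\bibitem{manin} Yu. I. Manin, {\it Cubic Forms}, second edition, North-Holland, 1986.

\bibitem{massarenti} A. Massarenti, {\it Unirational Fano threefolds}, arXiv:2608.22333.

\bibitem{stva} C. Salgado, D. Testa and A. V\'arilly-Alvarado, {\it On the unirationality of del Pezzo surfaces of degree 2}, J. London Math. Soc. {\bf 90} (2014), 121--139.

\bibitem{svl} C. Salgado and R. van Luijk, {\it Density of rational points on del Pezzo surfaces of degree one}, Adv. Math. {\bf 261} (2014), 154--199.

\bibitem{serre} J.-P. Serre, {\it Local Fields}, Springer, 1979.

\bibitem{silverman} J. H. Silverman, {\it The Arithmetic of Elliptic Curves}, second edition, Springer, 2009.

\bibitem{ulmer} D. Ulmer, {\it Elliptic curves over function fields}, in: Arithmetic of $L$-functions, IAS/Park City Math. Ser. {\bf 18}, Amer. Math. Soc., 2011, 211--280.

\bibitem{zou} H. Zou, {\it Rational multisections and unirationality of supersingular K3 surfaces}, arXiv:2611.26115.

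\end{thebibliography}

\end{document}
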